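\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\title{Pointwise bounds for spherically symmetric and nozzle flows of the isentropic Euler equations with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spherically symmetric solutions of the isentropic Euler equations can become unbounded in finite time, and the existing global solutions for general large data are controlled only in integral norms. We show that the loss of boundedness can be confined to the innermost particle of the gas. In every dimension $d\geq2$, for every $\gamma>1$ and all bounded radial data of finite relative energy $E$, we construct a global entropy solution, origin included, such that
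$|u|+\rho^{(\gamma-1)/2}\leq C(M+\sqrt{E/m})$.
Here $M$ is the amplitude of the data, $m(t,r)$ is the mass inside the sphere of radius $r$, and $C$ depends only on $\gamma$ and $d$. We also prove the global existence of bounded entropy solutions for arbitrary bounded data outside a ball, and in nozzles of bounded variation with no smallness condition on the cross-section. The proofs use weighted Lyapunov functions for the sup norm, with weights built from the energy and the mass of the solution.
\end{abstract}

\section*{Introduction}

A gas that moves in a duct of variable section, or radially in space, obeys a one-dimensional hyperbolic system with a geometric source term. Without this term the Riemann invariants satisfy a maximum principle, on which the existence theory for large bounded data rests \cite{DiPerna,DCL,LPT,LPS}. The source term is quadratic in the Riemann invariants, so the same argument only gives a Riccati inequality and a bound for a short time. The obstruction is partly real: converging waves can focus at the origin and reach an infinite amplitude \cite{JT,MRRS}.

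Two questions arise. Can a radial flow with large data be continued for all time in such a way that it stays bounded away from the centre? If focusing is ruled out by the geometry, as in a nozzle or outside a ball, does every bounded initial state give a global solution that is bounded on bounded time intervals? To our knowledge both are open for $\gamma>1$. The available $L^\infty$ estimates restrict either the geometry or the incoming waves, and the theory of finite-energy solutions gives no pointwise bound. We answer both questions positively. In the first one, the distance to the centre is measured by the enclosed mass.

Our starting point is the method used by Hayat \cite{Hayat} for the boundary stabilization of smooth solutions in the $C^1$ norm. A weighted sup norm is written as the limit of integral functionals in which the weight is raised to the power $p$. In the time derivative of these functionals, the terms of order $p$ have a sign when the weight satisfies a differential inequality, called the interior condition, and the other terms disappear as $p\to+\infty$. This scheme suits discontinuous solutions, because the weight is simply a test function in an entropy inequality. In particular, the weight can be rough and can depend on the solution. We use the energy located ahead of a given point. A sound wave of large amplitude crosses energy at a high rate, and only a finite amount of energy is available. This limits the amplification of the wave, and also the mass that it can cross.

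Section \ref{s1} presents the equations and their entropy solutions. Section \ref{s2} reviews earlier work and sets up the weighted estimate. The main results are stated in Section \ref{s3} and proved in Section \ref{s4}. Section \ref{s5} discusses their scope.

\section{Preliminary properties of isentropic flows with a geometric source term}\label{s1}

Let $\gamma>1$ and $\theta=(\gamma-1)/2$. The isentropic Euler equations in $\R^d$ are
\begin{equation}\label{euler}
\rho_t+\dv(\rho\mathbf u)=0,\qquad
(\rho\mathbf u)_t+\dv(\rho\mathbf u\otimes\mathbf u)+\nabla P=0,\qquad
P=\frac{\theta^2}{\gamma}\rho^\gamma,
\end{equation}
where the constant in the pressure is a normalization. Radial flows and nozzle flows are both described by
\begin{equation}\label{nozzle}
(A\rho)_t+(A\rho u)_x=0,\qquad (A\rho u)_t+\big(A(\rho u^2+P)\big)_x=A'P,\qquad x\in\R.
\end{equation}
The cross-section $A$ is locally Lipschitz and positive, except that we allow $A(x)=|x|^{d-1}$. We set $u=0$ where $\rho=0$, and
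\[
a=\frac{A'}{A},\quad \sigma=\rho^\theta,\quad c=\theta\sigma,\quad w=u+\sigma,\quad z=u-\sigma,\quad V=|u|+\sigma=\max(w,-z).
\]
Thus $c$ is the sound speed and $w$, $z$ are the Riemann invariants. Smooth solutions satisfy
\begin{equation}\label{riemann}
w_t+(u+c)w_x=-auc,\qquad z_t+(u-c)z_x=auc .
\end{equation}

Let $\nu$ be the probability measure on $(-1,1)$ proportional to $(1-s^2)^\lambda ds$, where $\lambda=(1-\theta)/(2\theta)$. Its second moment is $\theta/\gamma$. For $\psi\in C^1(\R)$, writing $\xi=u+s\sigma$, define
\begin{equation}\label{pairs}
\begin{gathered}
\eta_\psi=\rho\int\psi(\xi)\,d\nu,\qquad q_\psi=\rho\int(u+sc)\psi(\xi)\,d\nu,\\
S_\psi=q_\psi-\rho u\,\partial_\rho\eta_\psi=\rho c\int s\big(\psi(\xi)-u\psi'(\xi)\big)\,d\nu,
\end{gathered}
\end{equation}
where $\partial_\rho$ is taken at fixed $u$. The $(\eta_\psi,q_\psi)$ are the weak entropy pairs \cite{LPT}. These three quantities are continuous functions of $(\rho,\rho u)$ on every set where $V$ is bounded. The subscript $0$ denotes initial values.

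\begin{defn}\label{defsol}
Let $T\in(0,+\infty]$ and $V_0\in L^\infty(\R)$. A pair $(\rho,u)$ with $\rho\geq0$ is a \emph{bounded entropy solution} on $[0,T)$ if $V\in L^\infty((0,T')\times\R)$ for all $T'<T$ and
\begin{equation}\label{entropy}
\iint\big(A\eta_\psi\varphi_t+Aq_\psi\varphi_x+A'S_\psi\varphi\big)\,dx\,dt+\int A\eta_\psi(\rho_0,u_0)\varphi(0,x)\,dx\geq0
\end{equation}
for every convex $\psi\in C^1(\R)$ and every Lipschitz $\varphi\geq0$ with compact support in $[0,T)\times\R$. It is \emph{global} if $T=+\infty$.
\end{defn}

The choices $\psi=\pm1$ and $\psi=\pm\xi$ give \eqref{nozzle}. We call \emph{Lebesgue time} a Lebesgue point of $t\mapsto(\rho,\rho u)(t)\in L^1_{loc}(\R)$. The integration in \eqref{entropy} can be stopped at such a time $t$, the right-hand side being then $\int (A\eta_\psi\varphi)(t,x)\,dx$. Hence solutions can be concatenated at Lebesgue times.

The reflection $(\rho,u,A)(x)\mapsto(\rho,-u,A)(-x)$ preserves Definition \ref{defsol} and exchanges $w$ and $-z$. Data and solutions that it leaves unchanged are called \emph{symmetric}. Radial flows outside a solid ball of radius $\delta\geq0$ are the symmetric solutions for
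\begin{equation}\label{Adelta}
A(x)=r^{d-1},\qquad r=\delta+|x|,\qquad d\geq2 .
\end{equation}
For a symmetric solution, the first equation of \eqref{nozzle} has a locally Lipschitz potential that is odd in $x$, namely the enclosed mass:
\begin{equation}\label{mass}
m(t,x)=\int_0^xA\rho\,dy,\qquad m_x=A\rho,\qquad m_t=-A\rho u .
\end{equation}

We use the following classical result of DiPerna, Ding--Chen--Luo, Lions--Perthame--Tadmor and Lions--Perthame--Souganidis \cite{DiPerna,DCL,LPT,LPS}.

\begin{thm}\label{classical}
Let $\gamma>1$.
\begin{enumerate}
\item If $A\equiv1$ and $V_0\in L^\infty(\R)$, there is a global bounded entropy solution with $V\leq\|V_0\|_\infty$. It can be chosen symmetric if the data are symmetric.
\item Let $(\rho_n,u_n)$ be defined on an open subset of $\R^2$, with $V_n$ locally uniformly bounded. Assume that $\partial_t\eta_\psi(\rho_n,u_n)+\partial_xq_\psi(\rho_n,u_n)$ is locally bounded in the space of measures for each convex $\psi\in C^2(\R)$. Then a subsequence of $(\rho_n,\rho_nu_n)$ converges almost everywhere.
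\end{enumerate}
\end{thm}

The symmetry in the first statement is inherited from the viscous approximation. The second statement is the compensated compactness theorem of these papers, whose $H^{-1}_{loc}$ hypothesis follows here from Murat's lemma. Local existence for \eqref{nozzle} is a standard consequence (compare \cite{DCL,MT}). We prove it in the Appendix in the form that we need.

\begin{prop}\label{local}
Let $a\in L^\infty(\R)$ and $V_0\leq M$. There is a bounded entropy solution on $[0,T_0)$, where $T_0>0$ depends only on $\gamma$, $\|a\|_\infty$ and $M$. It can be chosen symmetric if $A$ and the data are symmetric.
\end{prop}

Suppose that, for each finite $T$, all bounded entropy solutions with given data obey a common bound on their interval of existence intersected with $[0,T]$. Restarting at Lebesgue times, Proposition \ref{local} then gives a global solution. So when $a$ is bounded, only a priori estimates are needed.

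\section{Context and previous results}\label{s2}

\paragraph{Bounded solutions}
Outside a ball, global solutions are known for the isothermal gas $\gamma=1$ \cite{MMU}, and local ones for $\gamma>1$ \cite{MT}. Chen and Glimm \cite{CG} proposed a global $L^\infty$ theory for nozzles and for the exterior of a ball. Their $L^\infty$ estimate has been disputed (see \cite{Tsuge06}), and later works make additional assumptions. In the radial case the incoming Riemann invariant is restricted. It has a sign in \cite{Chen97}, so that the gas moves outwards, and it has a sign or a prescribed decay at infinity in \cite{Tsuge06,HLY}. For general nozzles and large data, Tsuge \cite{Tsuge17} and Cao, Huang and Yuan \cite{CHY} obtain bounds that are uniform in time, provided $|a|$ has a majorant whose integral is below a threshold depending on $\gamma$.

These works use invariant regions that depend on $x$. The difficulty can be read on \eqref{riemann}. A barrier $w\leq\Phi(x)$ requires $(u+c)\Phi'+auc\geq0$, which fails at the sonic states $u+c=0$ wherever $a>0$. Such states must be excluded by the barrier for $z$, and the resulting coupled conditions restrict the geometry. The interior condition of \cite{Hayat} is a coupled system of the same kind, and it need not have a solution either.

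\paragraph{Finite-energy solutions}
LeFloch and Westdickenberg \cite{LW} and Chen and Perepelitsa \cite{CP} avoided $L^\infty$ estimates and built global solutions of finite energy. This theory covers general nozzles \cite{CS}, gives weak solutions of \eqref{euler} across the origin \cite{Schrecker}, and allows a positive density at infinity \cite{CW}. Besides the energy, it controls local space-time integrals of quantities such as $\rho^{\gamma+1}$ and $\rho|u|^3$. It does not say where the solution is bounded.

\paragraph{Origin of the tools}
Proposition \ref{comparison} below carries the functionals of \cite{Hayat}, which build on those of Coron and Bastin \cite{CB}, over to entropy solutions. Deriving invariant regions from entropies of exponential type goes back to Lax \cite{Lax}. Correcting the Riemann invariants by a primitive of a combination of energy and mass is an idea of Tsuge \cite{Tsuge23}, who used it in a difference scheme for the plane flow with a time-periodic force on a bounded interval. We add two facts. Such a weight absorbs the quadratic geometric source with no smallness condition (Lemma \ref{interior}). A second weight of this type keeps the large waves created at the origin from reaching the rest of the gas (proof of Theorem \ref{radial}).

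\paragraph{Notation and weighted estimate}
Fix a density at infinity $\bar\rho\geq0$, and let $\bar\sigma=\bar\rho^{\,\theta}$ and $\bar P=P(\bar\rho)$. For $\psi=\xi^2/2$, \eqref{pairs} gives $S_\psi=0$ and the energy pair $\eta_*=\frac12\rho u^2+P/(\gamma-1)$, $q_*=u(\eta_*+P)$. The relative energy and its flux are
\begin{equation}\label{relative}
\begin{split}
\bar\eta&=\eta_*-\tfrac\theta2\bar\sigma^2\rho+\bar P=\tfrac12\rho u^2+\frac{P-\bar P-P'(\bar\rho)(\rho-\bar\rho)}{\gamma-1}\geq0,\\
\bar q&=q_*-\tfrac\theta2\bar\sigma^2\rho u=u(\bar\eta+P-\bar P).
\end{split}
\end{equation}
They satisfy \eqref{entropy} with no source term. We say that the data \emph{have size $(M,E)$}, with $M,E\in(0,+\infty)$, if
\begin{equation}\label{size}
\max(\|V_0\|_\infty,\bar\sigma)\leq M,\qquad \int_\R A\bar\eta(\rho_0,u_0)\,dx\leq E .
\end{equation}

Shocks dissipate energy, so our weights need not be Lipschitz in time. A one-sided bound is enough.

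\begin{defn}\label{defweight}
Let $(\rho,u)$ be a bounded entropy solution on $[0,T)$. A \emph{weight} is a function $\Phi$ on $(0,T)\times\R$, given with an initial value $\Phi_0$ and a function $b$, with the following property. After setting $\Phi=\Phi_0$ and $b=0$ for $t<0$, the functions $\Phi$, $\Phi_x$, $b$ belong to $L^\infty_{loc}((-\infty,T)\times\R)$ and $\Phi_t\geq b$ in the sense of distributions. We write
\[
D\Phi=b+(u+c)\Phi_x .
\]
\end{defn}

A locally Lipschitz function is a weight with $b=\Phi_t$, and a sum of weights is a weight. The averages $\Phi^\varepsilon(t)=\varepsilon^{-1}\int_{t-\varepsilon}^t\Phi$ are locally Lipschitz, and satisfy $\Phi^\varepsilon(0)=\Phi_0$ and $\Phi^\varepsilon_t\geq b^\varepsilon$. Moreover $(\Phi^\varepsilon,\Phi^\varepsilon_x,b^\varepsilon)\to(\Phi,\Phi_x,b)$ almost everywhere, with local bounds. It follows that if $G\in C^1(\R)$ is nondecreasing, then $G(\Phi)$ is a weight and $DG(\Phi)=G'(\Phi)D\Phi$.

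\begin{prop}\label{comparison}
Let $(\rho,u)$ be a bounded entropy solution on $[0,T)$, and let $\Phi\geq0$ be a weight with $w_0\leq\Phi_0$. Assume that, on the set $\cO=\{w>\Phi\}$, the function $a$ is bounded and the interior condition
\begin{equation}\label{IC}
D\Phi+auc\geq0
\end{equation}
holds almost everywhere. Then $w\leq\Phi$ almost everywhere.
\end{prop}

\begin{proof}
Fix $T'<T$ and $R>0$. Let $L$ be a bound of $|u|+c$ on $(0,T')\times\R$, and set
\begin{equation}\label{cone}
\omega(t,x)=\min\big(1,(R-|x|-Lt)_+\big).
\end{equation}
For an integer $p\geq1$, let $\eta_p$, $q_p$, $S_p$ be given by \eqref{pairs} with $\psi(\xi)=e^{p\xi}$, and let
\[
I_p(t)=\int\omega Ae^{-p\Phi}\eta_p\,dx .
\]
In this proof $C$ may depend on everything except $p$. We have
\[
q_p=(u+c)\eta_p-Q_p,\qquad S_p=(1-pu)(c\eta_p-Q_p),\qquad Q_p:=\rho c\int(1-s)e^{p\xi}d\nu .
\]
With $h=p\sigma$,
\[
\frac{pQ_p}{\eta_p}=\theta\,\frac{\int h(1-s)e^{-h(1-s)}d\nu}{\int e^{-h(1-s)}d\nu}.
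\]
This is a continuous function of $h\geq0$, which tends to $\theta(\lambda+1)$ at infinity. Hence $0\leq pQ_p\leq C\eta_p$.

Use $\varphi=\omega e^{-p\Phi^\varepsilon}$ in \eqref{entropy}, stopped at a Lebesgue time. Since $|q_p|\leq L\eta_p$, we have $\omega_t\eta_p+\omega_xq_p\leq0$. Using $\Phi_t^\varepsilon\geq b^\varepsilon$ and letting $\varepsilon\to0$, we get for almost every $t<T'$
\[
I_p(t)\leq I_p(0)+\int_0^t\!\!\int\omega e^{-p\Phi}\,\mathcal T_p\,dx\,dt',
\]
where
\[
\begin{split}
\mathcal T_p&=-pA(b\eta_p+\Phi_xq_p)+A'S_p\\
&=-p(AD\Phi+A'uc)\eta_p+pA\Phi_xQ_p+A'(c\eta_p-Q_p+puQ_p).
\end{split}
\]
We estimate this on the support of $\omega$. On $\cO$, the assumptions give $\mathcal T_p\leq CA\eta_p$. Outside $\cO$ we have $e^{-p\Phi}\eta_p\leq\rho$, so $e^{-p\Phi}\mathcal T_p\leq Cp$. For the same reason $I_p(0)\leq C$. Therefore $I_p(t)\leq Cp+C\int_0^tI_p$, and $I_p(t)\leq Cp$ by Gronwall's lemma.

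Now $I_p(t)^{1/p}$ is the $L^p$ norm of $e^{u+s\sigma-\Phi}$ for the finite measure $\omega A\rho\,dx\,d\nu(s)$. Letting $p\to+\infty$ gives $u+s\sigma\leq\Phi$ almost everywhere for this measure. Hence $w\leq\Phi$ almost everywhere on $\{\omega\rho>0\}$. On $\{\rho=0\}$ we have $w=0\leq\Phi$. As $R$ and $T'$ are arbitrary, the proof is complete.
\end{proof}

\section{Main results}\label{s3}

Throughout, $\gamma>1$ and $\bar\rho\geq0$ are arbitrary. The first result is an a priori estimate for radial flows.

\begin{thm}\label{radial}
Let $A$ be given by \eqref{Adelta}, with $\delta\geq0$. Every symmetric bounded entropy solution on $[0,T)$ with data of size $(M,E)$ satisfies
\begin{equation}\label{main}
|u|+\rho^\theta\leq C\left(M+\sqrt{\frac{E}{|m|}}\right)\quad\text{almost everywhere},
\end{equation}
where $C$ depends only on $\gamma$ and $d$.
\end{thm}

For $\delta=0$ this applies in particular to a smooth imploding solution up to its blow-up time. The second result shows that the estimate can be kept for all time.

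\begin{thm}\label{global}
Let $A(x)=|x|^{d-1}$ with $d\geq2$, and take symmetric data of size $(M,E)$. There exist functions $\rho(t,r)\geq0$ and $u(t,r)$, defined for $t>0$ and $r>0$, with the following properties.
\begin{enumerate}
\item The fields $\rho(t,|y|)$ and $u(t,|y|)\,y/|y|$ solve \eqref{euler} with these data, in the sense of distributions on $[0,+\infty)\times\R^d$. At almost every time, their total relative energy is at most the initial one.
\item The mass $m(t,r)=\int_0^r\rho(t,r')r'^{\,d-1}dr'$ has a continuous representative on $[0,+\infty)^2$, and \eqref{main} holds.
\item The entropy inequality \eqref{entropy} holds for every convex $\psi\in C^1(\R)$ if $\varphi$ is supported in $\{m>0\}$. It holds for every $\varphi$ supported in $\{r>0\}$ if, in addition, $\psi(\xi)=O(|\xi|^j)$ at infinity for some $j<2$.
\end{enumerate}
\end{thm}

\begin{rmk}
The solution is thus locally bounded in the open set $\{m>0\}$, and bounded on $\{m\geq m_1\}$ uniformly in time for each $m_1>0$. At a given time, $\{m=0\}$ is the origin, or a ball of vacuum centred there. If $\bar\rho>0$, the solution is bounded outside a fixed ball, uniformly in time (see \eqref{far}). The last term of \eqref{main} cannot be replaced by a constant depending on the data, since smooth radial solutions of finite energy can implode \cite{MRRS}.
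\end{rmk}

For nozzles we introduce, for a measurable set $\Sigma\subset\R$,
\begin{equation}\label{NJ}
N_\Sigma=\operatorname*{ess\,sup}_\Sigma\frac{|a|}{A},\qquad J_\Sigma=\int_\Sigma\frac{|a|^{1+\theta}}{A^\theta}\,dx,\qquad
\Gamma_\Sigma=N_\Sigma^\theta+\min\Big(J_\Sigma,\frac{EN_\Sigma^{1+\theta}}{\bar P}\Big).
\end{equation}
When $\bar P=0$ the minimum is understood to be $J_\Sigma$.

\begin{thm}\label{uniform}
Assume that $a\in L^\infty(\R)$ and $N_\R<+\infty$. If $\bar\rho=0$, assume also that $J_\R<+\infty$. For all data of size $(M,E)$, system \eqref{nozzle} has a global bounded entropy solution. Every bounded entropy solution with these data satisfies the time-independent bound
\[
|u|+\rho^\theta\leq C\Big(M+\big(E^\theta\,\Gamma_\R\big)^{1/\gamma}\Big),
\]
where $C$ depends only on $\gamma$.
\end{thm}

The assumption of finite energy can be removed if the bound is allowed to grow.

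\begin{thm}\label{bounded}
Assume that $a\in L^\infty(\R)$, that $N_\R$ and $J_\R$ are finite, and that $\int_\R|a|^nA\,dx<+\infty$ for some $n\geq2$. For all data with $V_0\leq M$, system \eqref{nozzle} has a global bounded entropy solution. Every bounded entropy solution with these data satisfies $|u|+\rho^\theta\leq Ce^{Ct}$, where $C$ depends only on $\gamma$, $A$, $n$ and $M$.
\end{thm}

In both theorems the global solution can be chosen symmetric if $A$ and the data are symmetric.

\begin{rmk}
The assumptions on $A$ in both theorems hold whenever $a\in L^1(\R)\cap L^\infty(\R)$, however large its norms, because $A$ is then bounded above and below. They also hold for \eqref{Adelta} with $\delta>0$, taking $n=d+1$. So Theorem \ref{bounded} solves the problem outside a ball for arbitrary bounded radial data. When $\bar\rho>0$, Theorem \ref{uniform} requires no decay of $a$, and covers for instance all periodic Lipschitz cross-sections.
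\end{rmk}

\section{Weighted $L^\infty$ estimates for entropy solutions}\label{s4}

We begin with two lemmas. The first one bounds from below the rate at which a large wave crosses energy. The second one turns this bound into the interior condition.

The integral $\int(1-s)\xi^2d\nu$ is a positive definite quadratic form in $(u,\sigma)$. So there is $\kappa>0$, depending only on $\gamma$, such that
\begin{equation}\label{kappa}
(u+c)\eta_*-q_*=\rho c\int(1-s)\frac{\xi^2}{2}\,d\nu\geq3\kappa\rho cV^2 .
\end{equation}
We fix $K$, depending only on $\gamma$, such that
\begin{equation}\label{K}
K^2\geq2\gamma,\qquad \frac{\theta}{2K^2}\leq\kappa,\qquad \Big(\frac2K\Big)^{\gamma/\theta}\leq\kappa .
\end{equation}
Note that where $w>0$, either $u>\sigma$ or $|u|\leq\sigma$.

\begin{lem}\label{energy}
For a bounded entropy solution with data of size $(M,E)$, the integral $\int_\R A\bar\eta\,dx$ is at most its initial value at almost every time. The function
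\[
\cE(t,x)=E-\int_x^{+\infty}A\bar\eta\,dy
\]
is a weight with values in $[0,E]$, and on $\{w>K\bar\sigma\}$ it satisfies
\begin{equation}\label{flux}
D\cE\geq A\big(\kappa\rho cV^2+\bar P\,u\,\mathbf 1_{\{u>\sigma\}}\big).
\end{equation}
\end{lem}

\begin{proof}
On any set where $V$ is bounded, there is $L$ such that $|\bar q|\leq L\bar\eta$. For $\bar\rho=0$ this is clear from \eqref{relative}. For $\bar\rho>0$, it holds because $\bar\eta$ controls $u^2+(\rho-\bar\rho)^2$ when $\rho\geq\bar\rho/2$, and is bounded below by a positive constant otherwise. Testing the energy inequality with \eqref{cone} and letting $R\to+\infty$ gives the first statement. In particular $A\bar\eta$ and $A\bar q$ are integrable on $(0,T')\times\R$ for $T'<T$.

After a cut-off at $x=+\infty$, we may therefore test the energy inequality with $\int_{-\infty}^x\zeta(t,y)\,dy$, where $\zeta\geq0$ is a test function. By Fubini's theorem, the result says that $\cE$ is a weight with $b=-A\bar q$. Since $\cE_x=A\bar\eta$, we deduce from \eqref{relative} and \eqref{kappa} that
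\[
D\cE=A\big((u+c)\bar\eta-\bar q\big)\geq A\Big(3\kappa\rho cV^2-\tfrac\theta2\bar\sigma^2\rho c+\bar Pu\Big).
\]
Let $w>K\bar\sigma$. Then $\frac\theta2\bar\sigma^2\leq\kappa V^2$, which proves \eqref{flux} if $u>\sigma$. If $|u|\leq\sigma$, then $\sigma\geq K\bar\sigma/2$. As $P=(\theta/\gamma)\rho c\sigma$, we obtain
\[
\bar P|u|\leq(2/K)^{\gamma/\theta}P\sigma\leq\kappa\rho cV^2,
\]
and \eqref{flux} follows again.
\end{proof}

\begin{lem}\label{interior}
There is $C_1$, depending only on $\gamma$, with the following property. Let $k,E>0$ and $\bar P\geq0$. Let $\cE$ be a weight that takes its values, initial ones included, in $[0,E]$, and that satisfies \eqref{flux} on $\{w>k\}$. Let $\Sigma\subset\R$ be a measurable set on which $a$ is bounded, and assume that
\begin{equation}\label{klarge}
k^\gamma\geq C_1E^\theta\,\Gamma_\Sigma .
\end{equation}
Then there is a weight $\Phi$ with values, initial ones included, in $[k,3k]$, such that \eqref{IC} holds almost everywhere on $\{w>k,\ x\in\Sigma\}$.
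\end{lem}

\begin{proof}
Define
\[
\rho_1(x)=\frac{E|a|}{\kappa k^2A},\qquad g(x)=\mathbf 1_\Sigma\Big(\theta|a|\rho_1^\theta-\frac{kA\bar P}{E}\Big)_+ .
\]
We claim that, for $C_1$ large enough,
\begin{equation}\label{two}
(2\rho_1)^\theta\leq\frac k2\quad\text{on }\Sigma,\qquad\qquad\int_\R g\,dx\leq k .
\end{equation}
Recall that $\gamma=1+2\theta$. The first inequality holds when $k^\gamma\geq2(2EN_\Sigma/\kappa)^\theta$. The second holds when $k^\gamma\geq\theta\kappa^{-\theta}E^\theta J_\Sigma$. It also holds, with $g=0$, when $\bar Pk^\gamma\geq\theta\kappa^{-\theta}(EN_\Sigma)^{1+\theta}$. This proves the claim.

The function $g$ is bounded, and
\[
\Phi=k+\frac kE\,\cE+\int_{-\infty}^xg\,dy
\]
is a weight with values in $[k,3k]$. Consider a point where $w>k$ and $x\in\Sigma$. If $a=0$, then $g=0$ and \eqref{IC} follows from \eqref{flux}. Otherwise, \eqref{flux} and $V>k$ give
\[
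D\Phi\geq|a|cV\frac{\rho}{\rho_1}+\frac{kA\bar P}{E}\,u\,\mathbf 1_{\{u>\sigma\}}+(u+c)g .
\]
If $u>\sigma$, we deduce
\[
D\Phi\geq|a|u\Big(c\,\frac{\rho}{\rho_1}+\theta\rho_1^\theta\Big)\geq|a|uc,
\]
using the first term in the bracket when $\rho\geq\rho_1$ and the second when $\rho<\rho_1$. If $|u|\leq\sigma$, then $\sigma>k/2$. By \eqref{two} we have $\rho\geq2\rho_1$, hence also $g\leq|a|c$. Therefore
\[
D\Phi\geq2|a|cV-g|u|\geq|a|\,|u|\,c .
\]
In both cases \eqref{IC} holds.
\end{proof}

We prove Theorem \ref{uniform} first, since it provides the approximate solutions for Theorem \ref{global}.

\begin{proof}[Proof of Theorem \ref{uniform}]
Take $k=KM+(C_1E^\theta\Gamma_\R)^{1/\gamma}$. Lemmas \ref{energy} and \ref{interior}, with $\Sigma=\R$, give a weight $\Phi$ such that $\Phi_0\geq k\geq w_0$ and \eqref{IC} holds on $\{w>k\}\supset\{w>\Phi\}$. Proposition \ref{comparison} yields $w\leq3k$. The assumptions are invariant under reflection, so $-z\leq3k$ as well. This is the a priori bound, and global existence follows from Proposition \ref{local}.
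\end{proof}

\begin{proof}[Proof of Theorem \ref{radial}]
The constants in this proof depend only on $\gamma$ and $d$. By decreasing $T$ we may assume that $\Lambda:=\|V\|_{L^\infty((0,T)\times\R)}$ is finite. The final estimate will not involve $\Lambda$. Fix $k\geq KM$.

\emph{Step 1: the interior condition holds outside a core of small mass.}
Let $\Sigma=\{x: r\geq r_0\}$ with $r_0>0$. Since $|a|=(d-1)/r$,
\[
N_\Sigma\leq(d-1)r_0^{-d},\qquad J_\Sigma\leq2(d-1)^{1+\theta}\int_{r_0}^{+\infty}r^{-1-\theta d}dr=Cr_0^{-\theta d}.
\]
So \eqref{klarge} holds if we choose $r_0^d=C_2Ek^{-\gamma/\theta}$ with $C_2$ large enough. Let $\cE$ and $\Phi$ be the weights given by Lemmas \ref{energy} and \ref{interior}.

Where $\sigma\geq k$, we have by \eqref{relative} and \eqref{K}
\[
\bar\eta\geq\frac{\theta}{2\gamma}\rho\sigma^2-\frac\theta2\rho\bar\sigma^2\geq\frac{\theta}{4\gamma}\rho k^2 .
\]
Hence $\rho\leq k^{1/\theta}+Ck^{-2}\bar\eta$ everywhere. For $x\notin\Sigma$, this gives
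\[
|m(t,x)|\leq k^{1/\theta}r_0^d+CEk^{-2}\leq C_3Ek^{-2},
\]
because $(1-\gamma)/\theta=-2$. Setting $\mu=k^2m/E$, we have shown that
\begin{equation}\label{core}
|\mu|\leq C_3\quad\text{for }x\notin\Sigma .
\end{equation}

\emph{Step 2: two weights that isolate the core.}
By \eqref{mass}, $\pm\mu$ are weights and $D(\pm\mu)=\pm k^2A\rho c/E$. Consider the weights
\[
\Psi_1=C_3+\mu,\qquad\qquad\Psi_2=\frac{\cE}{E}+\kappa(C_3-\mu).
\]
The first one will handle the waves that approach the origin, and the second one those that leave it. Clearly $D\Psi_1\geq0$. On $\{w>k\}$, \eqref{flux} gives
\[
D\Psi_2\geq\frac{\kappa A\rho c}{E}\,(V^2-k^2)\geq0 .
\]
By \eqref{core}, both $\Psi_1$ and $\Psi_2$ are nonnegative for $x\notin\Sigma$.

Let $\chi\in C^1(\R)$ be nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,+\infty)$. For $i=1,2$, set
\[
\Phi_i=\Phi+\Lambda\,\chi(\Psi_i).
\]
This weight is at least $k$, also at the initial time, and it exceeds $\Lambda$ for $x\notin\Sigma$. Up to a null set, $\{w>\Phi_i\}$ is therefore contained in $\{w>k,\ x\in\Sigma\}$. There $a$ is bounded and
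\[
D\Phi_i+auc=(D\Phi+auc)+\Lambda\chi'(\Psi_i)D\Psi_i\geq0 .
\]
Proposition \ref{comparison} gives $w\leq\Phi_1$ and $w\leq\Phi_2$ almost everywhere.

\emph{Step 3: conclusion.}
Let $C_4=C_3+1+2/\kappa$. If $\mu\leq-C_4$, then $\Psi_1\leq-1$. If $\mu\geq C_4$, then $\Psi_2\leq-1$, since $\cE\leq E$. Hence $w\leq\Phi\leq3k$ almost everywhere on $\{|\mu|\geq C_4\}$. By symmetry, $-z(t,x)=w(t,-x)$ and $|\mu|$ is even in $x$. Thus
\[
V\leq3k\quad\text{almost everywhere on }\{k^2|m|\geq C_4E\}.
\]
Applying this to all rational $k\geq KM$ gives $V\leq3\max\big(KM,\sqrt{C_4E/|m|}\big)$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
For $\delta\in(0,1]$, take the cross-section \eqref{Adelta} and the data $\rho_0(\delta+|x|)$, $\sgn(x)u_0(\delta+|x|)$. These data have size $(M,E)$, so Theorem \ref{uniform} gives a global symmetric solution $(\rho_\delta,u_\delta)$. We view its restriction to $x>0$ as a function of $r>\delta$, and extend it by vacuum to $r<\delta$. By Theorem \ref{radial},
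\begin{equation}\label{approx}
V_\delta\leq C\big(M+\sqrt{E/m_\delta}\big).
\end{equation}
By Young's inequality, $\eta_*\leq C(\bar\eta+\bar P)$. So, by Lemma \ref{energy}, $\rho_\delta^\gamma$ and $\rho_\delta u_\delta^2$ are bounded in $L^\infty(0,+\infty;L^1((0,R),r^{d-1}dr))$ for every $R$. If $\bar\rho>0$, we also have $\rho\geq\bar\rho/2-C\bar\eta$ with $C$ depending on $\bar\rho$ and $\gamma$. In that case there is $R_0$, independent of $t$ and $\delta$, such that
\begin{equation}\label{far}
m_\delta(t,r)\geq1\quad\text{for }r\geq R_0 .
\end{equation}

\emph{Step 1: integrability up to the origin.}
We claim that for all $T,R>0$,
\begin{equation}\label{cubic}
\sup_{\delta}\int_0^T\!\!\int_0^R\rho_\delta V_\delta^3\,r^{d-1}dr\,dt<+\infty .
\end{equation}
This is a version of an estimate of \cite{LPT}, which was adapted to radial flows in \cite{LW,CP,Schrecker}. We work in the variable $x$ and omit $\delta$. Let $\eta_\pm$, $q_\pm$, $S_\pm$ correspond to the convex functions $\psi=\max(\pm\xi,0)^2$. Then $S_-=-S_+$. Since $s(s^2\sigma^2-u^2)$ is odd in $s$,
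\[
S_+=\rho c\int_{\{s\sigma>-u\}}s(s^2\sigma^2-u^2)\,d\nu=\rho c\int_{\{s\sigma>|u|\}}s(s^2\sigma^2-u^2)\,d\nu\geq0 .
\]
Moreover,
\[
q_+-q_-=\rho\Big(u\int\xi|\xi|\,d\nu+c\int s\,\xi|\xi|\,d\nu\Big)\geq C^{-1}\rho V^3 .
\]
Indeed $\xi|\xi|$ is odd and increasing, so the first term in the bracket is positive for $u\neq0$ and the second for $\sigma>0$. Both are homogeneous of degree three in $(u,\sigma)$.

Let $\zeta(x)\geq0$ be smooth with compact support. We test the inequalities for $\eta_\pm$ with $(1\mp\tanh x)\zeta$ and add them. The source terms add up to $-2\zeta A'S_+\tanh x$, which is nonpositive. We obtain, with $C$ depending only on $\gamma$,
\[
\int_0^T\!\!\int\frac{\zeta A\rho V^3}{\cosh^2x}\,dx\,dt\leq C\int\zeta A\,\eta_*|_{t=0}\,dx+C\int_0^T\!\!\int|\zeta'|A\rho V^3dx\,dt .
\]
If $\bar\rho=0$, then $A\rho V^3$ is integrable on $(0,T)\times\R$ for fixed $\delta$. We let $\zeta$ increase to $1$ with $\zeta'\to0$ uniformly, and the right-hand side has a limit at most $CE$. If $\bar\rho>0$, we fix $\zeta$ equal to $1$ for $|x|\leq\max(R,R_0)$. The right-hand side is then bounded independently of $\delta$, by \eqref{approx} and \eqref{far}. This proves \eqref{cubic}.

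\emph{Step 2: convergence.}
The $L^\gamma$ bound shows that the functions $m_\delta$ are locally bounded and locally equicontinuous in $r$, uniformly in $t$. By \eqref{mass}, they are uniformly Lipschitz in $t$ with values in $L^1(0,R)$. Averaging over short intervals in $r$, we see that they are locally equicontinuous in $(t,r)$. Along a sequence $\delta\to0$, they converge locally uniformly on $[0,+\infty)^2$ to a continuous function $m$, nondecreasing in $r$, with $m(t,0)=0$.

Let $\Omega=\{t>0,\ m>0\}$. On compact subsets of $\Omega$, $V_\delta$ is uniformly bounded for small $\delta$, by \eqref{approx}. There we have
\[
\partial_t\eta_\psi+\partial_rq_\psi\leq\frac{d-1}{r}(S_\psi-q_\psi)
\]
for convex $\psi$, with $\eta_\psi$, $q_\psi$ and the right-hand side uniformly bounded. So the left-hand side is locally bounded in the space of measures. By Theorem \ref{classical}, a subsequence of $(\rho_\delta,\rho_\delta u_\delta)$ converges almost everywhere in $\Omega$ to a limit $(\rho,\rho u)$. We set $\rho=u=0$ on $\{m=0\}$. At each time this set is an interval starting at $r=0$, on which $m_\delta\to0$. Hence $\rho_\delta\to0$ in $L^1_{loc}(r^{d-1}dr\,dt)$ on $\{m=0\}$.

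Let $f(u,\sigma)$ be continuous, with $|f|\leq C(1+V)^j$ for some $j\in[0,3)$. For every $L\geq1$ we have $\rho_\delta|f|\leq CL^j\rho_\delta+CL^{j-3}\rho_\delta V_\delta^3$. With \eqref{cubic} and the $L^\gamma$ bound, this shows that $\rho_\delta f$ is locally equi-integrable, and that it tends to $0$ in $L^1_{loc}$ on $\{m=0\}$. By Vitali's theorem,
\begin{equation}\label{strong}
\rho_\delta f(u_\delta,\sigma_\delta)\to\rho f(u,\sigma)\quad\text{in }L^1\big((0,T)\times(0,R),r^{d-1}dr\,dt\big)\text{ for all }T,R .
\end{equation}

\emph{Step 3: properties of the limit.}
Taking $f=1$ identifies $m$ as the mass of $\rho$, and \eqref{main} follows from \eqref{approx}. The energy bound follows from \eqref{strong}, because the added ball of vacuum has relative energy $\bar P\delta^d/d\to0$.

If $\varphi$ is supported in $\{m>0\}$, we pass to the limit in \eqref{entropy} by dominated convergence. If $\psi$ is convex and $\psi=O(|\xi|^j)$ with $1\leq j<2$, then $\psi'=O(|\xi|^{j-1})$. So $\eta_\psi$, $q_\psi$ and $S_\psi$ are $O(\rho(1+V)^{j+1})$, and \eqref{strong} applies. This proves the third statement.

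It remains to check \eqref{euler} across the origin. After integration over the spheres, its weak formulation becomes
\begin{gather*}
\iint(\rho\varphi_t+\rho u\varphi_r)\,r^{d-1}dr\,dt+\int\rho_0\varphi(0,r)\,r^{d-1}dr=0,\\
\iint\Big(\rho u\phi_t+(\rho u^2+P)\phi_r+\frac{d-1}{r}P\phi\Big)r^{d-1}dr\,dt+\int\rho_0u_0\phi(0,r)\,r^{d-1}dr=0 .
\end{gather*}
Here $\varphi$ and $\phi$ are smooth with compact support in $[0,+\infty)^2$. The function $\phi$ is the spherical mean of the radial component of a smooth vector field, so $\phi(t,0)=0$. By symmetry, $(\rho_\delta,u_\delta)$ satisfies the first identity, with its own data. It satisfies the second one with $\phi$ replaced by $\phi_\delta=\phi\,\min(1,(r/\delta-1)_+)$. Since $|\phi|\leq Cr$, the functions $\partial_t\phi_\delta$, $\partial_r\phi_\delta$ and $\phi_\delta/r$ are uniformly bounded, and $\phi_\delta=\phi$ for $r\geq2\delta$. Both identities now follow from \eqref{strong}.
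\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
We replace the energy by an entropy that vanishes on the data and is close to the energy for large states. Assume $M>0$. Constants now depend on $\gamma$, $A$, $n$ and $M$, but not on the solution. Let $\psi$ be the even convex $C^1$ function defined by
\[
\psi=0\ \text{ on }[0,M],\qquad\psi'(\xi)=2M\Big(\frac{\xi}{M}-1\Big)^{n-1}\text{ on }[M,2M],\qquad\psi'(\xi)=\xi\ \text{ on }[2M,+\infty).
\]
The function $\tilde\psi=\psi-\xi^2/2$ and its derivative are bounded, and $S_\psi=S_{\tilde\psi}$. Hence there is $V_1\geq1$ such that, for $V\geq V_1$,
\[
\eta_\psi\geq C^{-1}\rho V^2,\qquad|S_\psi|\leq C\rho c(1+|u|)\leq C\eta_\psi .
\]
On $[-V_1,V_1]$ we have $|\psi'|\leq C\psi^{1-1/n}$, so $|a\psi'|\leq C(\psi+|a|^n)$ by Young's inequality. Using this in \eqref{pairs} when $V\leq V_1$, we find that for all states
\begin{equation}\label{source}
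|A'S_\psi|\leq C_5A\big(\eta_\psi+|a|^n\big).
\end{equation}

Consider a bounded entropy solution on $[0,T)$, with $T$ finite. We have $\eta_\psi=0$ at $t=0$, and $|q_\psi|\leq(|u|+c)\eta_\psi$. Test \eqref{entropy} with \eqref{cone}, apply Gronwall's lemma and let $R\to+\infty$. This gives, for almost every $t$,
\[
\int_\R A\eta_\psi\,dx\leq B(t):=(e^{C_5t}-1)\int_\R A|a|^ndx .
\]
By \eqref{source}, it follows that $\int_\R|A'S_\psi|\,dx\leq B'(t)$. Arguing as in Lemma \ref{energy}, we see that
\[
\cE(t,x)=B(t)-\int_x^{+\infty}A\eta_\psi\,dy
\]
is a weight with $b=-Aq_\psi$, since $B'$ compensates the source term. It takes its values in $[0,E]$, where $E:=1+B(T)$. By \eqref{kappa},
\[
D\cE=A\rho c\int(1-s)\psi(\xi)\,d\nu\geq A\rho c\big(3\kappa V^2-\|\tilde\psi\|_\infty\big).
\]
So \eqref{flux} holds with $\bar P=0$ on $\{w>k\}$, provided $\kappa k^2\geq\|\tilde\psi\|_\infty$. We can choose $k\leq Ce^{CT}$ that satisfies this condition, $k\geq M$, and \eqref{klarge} with $\Sigma=\R$. Lemma \ref{interior} and Proposition \ref{comparison} give $w\leq3k$, and reflection gives $-z\leq3k$. Applying this on every shorter time interval proves the a priori bound. Global existence follows from Proposition \ref{local}.
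\end{proof}

\section{Further details}\label{s5}

\paragraph{Scaling}
Equations \eqref{euler} are invariant under the dilations of $(t,y)$, which multiply $E$ and $m$ by the same factor. They are also invariant under $(\mathbf u,\sigma)(t,y)\mapsto\ell\,(\mathbf u,\sigma)(\ell t,y)$, which multiplies $M$ and $\sqrt{E/m}$ by $\ell$. Estimate \eqref{main} respects both invariances. When $\bar\rho=0$, the energy inequality says that the mean of $V^2$ over the mass inside a sphere is at most $CE/m$. Up to the term $CM^2$, estimate \eqref{main} gives the same bound for the value of $V^2$ on that sphere.

\paragraph{What is not proved}
Theorems \ref{radial}, \ref{uniform} and \ref{bounded} bound every solution in the sense of Definition \ref{defsol}. After an implosion, however, \eqref{main} is established only for the solution built in Theorem \ref{global}. Uniqueness is unknown, and we do not claim the estimate for every finite-energy solution. If a cavity is present around the origin, we do not exclude unbounded values at its boundary. Finally, for data of infinite energy the bound of Theorem \ref{bounded} grows with time, whereas it is uniform under the smallness conditions of \cite{Tsuge17,CHY}. We do not know whether growth can occur in a nozzle of large variation.

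\appendix
\section{Appendix}

\subsection{Proof of Proposition \ref{local}}
We use a fractional step method, and write $U=(\rho,\rho u)$. Let $\tau>0$ be small and $t_0=0$. Starting from time $t_i$, solve the system with $A\equiv1$ by Theorem \ref{classical}. Stop at a Lebesgue time $t_{i+1}=t_i+\tau_i$ with $\tau_i\in(\tau/2,\tau)$. At that time, replace $(\rho,u)$ by $(\rho(1-\tau_iau),u)$. Both operations preserve symmetry. Call $U^\tau$ the resulting function, and set $\tilde U^\tau(t)=U^\tau(t_{i+1}^-)$ for $t\in(t_i,t_{i+1})$.

As long as $V\leq2M$, each step multiplies $\|V\|_\infty$ by at most $1+C\tau_i\|a\|_\infty M$, with $C$ depending only on $\gamma$. So there is $T_0>0$, depending only on $\gamma$, $\|a\|_\infty$ and $M$, such that $V\leq2M$ on $[0,2T_0]$ for small $\tau$.

Let $\psi\in C^2(\R)$ be convex. By \eqref{pairs}, and because $\rho^2\partial_\rho^2\eta_\psi$ is bounded on $\{V\leq2M\}$, the jump of $\eta_\psi$ at time $t_{i+1}$ is $\tau_ia(S_\psi-q_\psi)+O(\tau^2)$. Hence, for every Lipschitz $\varphi\geq0$ with compact support in $[0,T_0)\times\R$,
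\begin{equation}\label{split}
\iint\Big(\eta_\psi(U^\tau)\varphi_t+q_\psi(U^\tau)\varphi_x+a(S_\psi-q_\psi)(\tilde U^\tau)\varphi\Big)dx\,dt+\int\eta_\psi(U_0)\varphi(0,x)\,dx\geq-C_{\varphi,\psi}\,\tau .
\end{equation}
The distribution $\partial_t\eta_\psi(U^\tau)+\partial_xq_\psi(U^\tau)$ is the divergence of a bounded field. It is bounded above by the jumps, which form a locally bounded family of measures. So it is itself locally bounded in the space of measures. By Theorem \ref{classical}, $U^\tau\to U$ almost everywhere along a sequence $\tau\to0$.

We check that $\tilde U^\tau$ has the same limit. Integrate the homogeneous equations and the energy inequality between $t$ and $t_{i+1}$. This shows that $\tilde U^\tau-U^\tau\to0$ in the sense of distributions, and that
\[
\limsup_{\tau\to0}\iint\varphi\,\eta_*(\tilde U^\tau)\,dx\,dt\leq\iint\varphi\,\eta_*(U)\,dx\,dt
\]
for every test function $\varphi\geq0$. The function $\eta_*$ is continuous and strictly convex in $U$ on the compact convex set $\{V\leq2M\}$. By Jensen's inequality, every Young measure generated by $\tilde U^\tau$ is therefore the Dirac mass at $U$. Thus $\tilde U^\tau\to U$ in $L^1_{loc}$.

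We can now pass to the limit in \eqref{split}. Replacing $\varphi$ by $A\varphi$ gives \eqref{entropy} for convex $\psi\in C^2(\R)$, and then for convex $\psi\in C^1(\R)$ by mollification. \qed

\end{document}
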